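\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Lf}{\mathfrak{L}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\Gamma}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ad}{\mathrm{ad}}

\begin{document}

\title{Non-Integrability and Irreducibility of the $N$-Vortex Problem by Galoisian Methods}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for every $N\geq4$ and all non-zero real vorticities, each meromorphic first integral of the complexified planar $N$-vortex problem is a function of the classical ones. The Malgrange pseudogroup of the reduced problem is as large as the energy and the symplectic form allow, and the classical reduction to order $2N-6$ cannot be improved. The proof uses the monodromy of the higher variational equations along algebraic curves contained in the complex collision divisors. The general criterion on which it rests is proved in the Appendix.
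\end{abstract}

\tableofcontents

\medskip
\noindent\textbf{Keywords:} Point Vortices, Non-Integrability, Differential Galois Theory, Malgrange Pseudogroup.

\noindent\textbf{MSC 2020 Classification:} 37J30, 34M15, 76B47, 58H05.

\section*{Introduction}

The motion of three point vortices in the plane was integrated in the nineteenth century. Four or more vortices are expected to be non-integrable whatever their strengths; see \cite{aref} for the history. S.L. Ziglin \cite{ziglin80} proved this for three equal vortices and a fourth one of zero strength. J. Koiller and S.P. Carvalho \cite{KC} treated two strong opposite vortices with two weak ones. M.S.A.C. Castilla, V. Moauro, P. Negrini and W.M. Oliva \cite{CMNO} treated three equal vortices with a weak one. These proofs split real separatrices, and they need some vorticities to be small. We know of no result for arbitrary vorticities, nor of one that excludes all additional integrals when $N\geq5$. For gravitating bodies, arbitrary masses were handled in \cite{MPC} by linearizing along homographic solutions.

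Let $\G_1,\dots,\G_N$ be non-zero real numbers. After multiplying time by an imaginary constant, the equations of motion are
\[
(V_\G)\qquad \dot z_j=\sum_{k\neq j}\frac{\G_k}{w_j-w_k},\qquad
\dot w_j=-\sum_{k\neq j}\frac{\G_k}{z_j-z_k},
\]
and physical motions satisfy $w_j=\bar z_j$. We regard $z$ and $w$ as independent. The phase space $M\subset\CC^{2N}$ is defined by $z_j\neq z_k$ and $w_j\ne w_k$ for $j\neq k$. The classical integrals are
\[
H=\sum_{j<k}\G_j\G_k\log\big((z_j-z_k)(w_j-w_k)\big),
\]
\[
P=\sum\G_jz_j,\qquad Q=\sum\G_jw_j,\qquad I=\sum\G_jz_jw_j .
\]
Let $\widetilde M\to M$ be the smallest covering on which $H$ is single-valued. Our result is the following; the terms used in (2) and (3) are defined in Section 1.

\begin{theorem}\label{main}
Let $N\geq4$ and let $\G_1,\dots,\G_N$ be non-zero real numbers.
\begin{enumerate}
\item[(1)] Every meromorphic first integral $F$ of $(V_\G)$ on $\widetilde M$ satisfies
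$dF\wedge dH\wedge dP\wedge dQ\wedge dI=0$.
\item[(2)] The Malgrange pseudogroup of the reduced system is maximal.
\item[(3)] The reduced system is irreducible below order $2N-6$.
\end{enumerate}
\end{theorem}

In particular $(V_\G)$ is not Liouville integrable by meromorphic functions. No growth condition is imposed on $F$ at the collisions or at infinity. The theorem says nothing about real-analytic integrals without a meromorphic extension, which \cite{ziglin80,KC,CMNO} do exclude for their parameters. Nor does it concern special levels of the classical integrals: four vortices with $\sum\G_j=P=Q=0$ are integrable \cite{eckhardt}.

The method comes from G. Casale and J.-A. Weil \cite{CW}. They bound the Malgrange pseudogroup of a second order equation from below by the Galois groups of its variational equations along one algebraic solution, following \cite{MRS,casale-MR}. They then show that two checks force it to be maximal: the first variational group must be large, and some higher one must have large dimension.

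We apply this scheme to curves lying outside the phase space. The divisor $z_1=z_2$ is ruled by lines which are leaves of the foliation by trajectories, and the holonomy of these lines is given to first order by hypergeometric periods. These periods generate a Lie algebra of Hamiltonians on the phase space of $N-1$ vortices. For $N=4$ we show directly that it is as large as possible. For $N\geq5$ we make two checks in the manner of \cite{CW}: the generic first variational equation of $N-1$ vortices has a large group, by induction, and the Lie algebra has infinite dimension.

Several other tools are borrowed. Periods appear as Melnikov integrals in \cite{morales}. Leading terms of invariants are used in \cite{ziglin82}, and for the Malgrange pseudogroup in \cite{casale-P1,CD}. Characteristic varieties are used to classify pseudogroups in \cite{GQS}.

Section 1 gives the definitions and states the criterion. The periods are computed in Section 2. Section 3 deals with four vortices and Section 4 carries out the induction. Appendix A contains a lemma on jets, and Appendix B proves the criterion.

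\section{Definitions}

Throughout, $n=N-3$. A \emph{unit} is a holomorphic function which does not vanish near the point under consideration. Multiplying all the $\G_j$ by a non-zero real number only changes the time scale.

\subsection{Reduction and Irreducibility}

Put $\{F,G\}=\sum_j\G_j^{-1}(\partial_{z_j}F\,\partial_{w_j}G-\partial_{w_j}F\,\partial_{z_j}G)$ and $X_G=\{\cdot,G\}$. Then $(V_\G)$ is the field $X=X_H$. The integrals $P,Q,I$ generate the group $E$ of translations of $z$, translations of $w$, and rotations $(z,w)\mapsto(cz,w/c)$. They commute with
\[
C=\sum_{j<k}\G_j\G_k(z_j-z_k)(w_j-w_k)=\Big(\sum\G_j\Big)I-PQ .
\]
The scaling $z\mapsto cz$ permutes the trajectories, so we may normalize $C$. The \emph{reduced phase space} is $B=\{C=1\}/E$. It is symplectic of dimension $2n+2$. It is a Zariski open subset of the product of two copies of the space of $N$-point configurations modulo affine maps. Both $X$ and $dH$ are rational on $B$.

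The next definition is that of Painlev\'e, Nishioka and Umemura \cite{nishioka,umemura} when $r=2$.

\begin{definition}
The reduced system is \emph{irreducible below order $r$} if the differential field $(\CC(B),X)$ does not embed in the last term of a tower $\CC=K_0\subset\dots\subset K_s$ of finitely generated differential fields in which each $K_{i+1}$
\begin{itemize}
\item has transcendence degree less than $r$ over $K_i$,
\item or is generated by solutions of a linear differential system over $K_i$,
\item or is generated by a point of a complex abelian variety whose logarithmic derivative is defined over $K_i$.
\end{itemize}
\end{definition}

Fixing the energy and eliminating time leaves a system of order $2n=2N-6$. Thus Theorem \ref{main}(3) is sharp.

\subsection{The Malgrange Pseudogroup}

An \emph{adapted frame} at a point of $B$ is a system $(h,u_1,\dots,u_{2n})$ of local first integrals of $X$, vanishing at that point, such that $dh=dH$ and the $u_i$ have canonical Poisson brackets. The $k$-jets of adapted frames form an algebraic principal bundle $R_k\to B$. Its group consists of the jets of the maps $(h,u)\mapsto(h,\varphi_h(u))$ with $\varphi_h$ symplectic and $\varphi_0(0)=0$. The field $X$ lifts to $R_k$.

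\begin{definition}
The Malgrange pseudogroup of the reduced system is \emph{maximal} if, for all $k\geq0$, every rational first integral $J$ of the lift of $X$ to $R_k$ satisfies $dJ\wedge dH=0$.
\end{definition}

The Malgrange pseudogroup of a foliation consists of the transformations preserving it and its rational differential invariants \cite{malgrange,CW}. Maximality thus means that it contains all those which preserve $H$ and the bracket of first integrals.

\subsection{Variational Equations at a Collision and the Criterion}

A \emph{corner} is a pair of forms $x=z_i-z_j$, $y=w_i-w_k$ with $\G_j=\G_k$ and $\{x,y\}=1/\mu\neq0$. We allow $j=k$. Let $M'=\{x=y=0\}$ and let $\zeta$ be the projection onto $M'$ along its symplectic orthogonal. In the coordinates $(x,y,\zeta)$, the functions $P$ and $Q$ depend on $\zeta$ only, while $I=I'(\zeta)+\mu xy$ and $C=C'(\zeta)+O(xy)$. The quotient $B'=\{C'=1\}/E$ of $M'$ is symplectic of dimension $2n$.

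Fix a small ball $U\subset M'$ around a generic point of $\{C'=1\}$. For $\zeta\in U$ and $x,y$ small,
\[
\e:=\exp\big(H/\G_i\G_j\big)=xy\times\text{unit}.
\]
Choose differences $a(\zeta)$ of two $z$'s and $b(\zeta)$ of two $w$'s which do not vanish on $U$. Let $\Sigma$ be the hypersurface $x/a=y/b$. It is transversal to $X$ near $x=y=0$, it is invariant under $E$ and the scalings, and it has coordinates $(\zeta,\tau)$ with $\tau^2=\e$.

On a level of $\e$ we can solve for $x=x(y,\zeta,\e)$. The trajectories are then the solutions of
\begin{equation}\label{iso}
\frac{d\zeta}{dy}=\mu\,\{\zeta,\,x(y,\zeta,\e)\}.
\end{equation}
For $\e=0$ we get the lines $\{x=0,\ \zeta\text{ constant}\}$. The Taylor coefficients of the nearby solutions satisfy the variational equations of all orders along these lines.

Start on $\Sigma$ and follow (\ref{iso}) out to a small fixed value $y_0$. Go around a loop which avoids the collisions and along which $x(y,\zeta,\e)$ returns to its initial determination. Then come back to $\Sigma$. This defines a map $\zeta\mapsto g(\zeta,\e)$. The same can be done with the roles of $x$ and $y$ exchanged. We call \emph{holonomy maps} the compositions of these maps and of their inverses.

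Holonomy maps are holomorphic in $(\zeta,\log\e)$, for $\zeta$ in a compact subset of $U$, $\arg\e$ bounded and $\e$ small. Estimates below are uniform on such sets, so they hold for derivatives too. Holonomy maps commute with $E$ and the scalings. They preserve every first integral defined on $\widetilde M$, because $H$ is constant along trajectories and has the same determination at both ends.

Between $\Sigma$ and $y_0$ we have $x=O(\e/y)$, so the passage from one to the other is $\id+O(\e\log\e)$. Conjugation by this passage does not change the leading term of $g-\id$. This term can therefore be computed at $y_0$.

\begin{definition}
An $E$-invariant function $G$ on $U$ is a \emph{leading Hamiltonian of weight $d\geq1$} if $\e^dG$ is homogeneous of degree one in $z$ and some holonomy map is $\id+\e^dX_G+o(\e^d)$.
\end{definition}

Consider a family of leading Hamiltonians. Restrict them to $\{C'=1\}$, so that they become functions on an open set $U'\subset B'$. Let $\Lf_d$ be the complex span of their iterated brackets of total weight $d$. With $h$ an auxiliary variable, put
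\[
\Lf=\sum_d\Lf_d,\qquad \widetilde\Lf=\bigoplus_d e^{dh}\Lf_d .
\]
The latter is a space of functions on $\CC\times U'$.

\begin{definition}
A vector space of holomorphic functions on a connected manifold is \emph{dense} if, for each $k$, its $k$-jets fill the space of $k$-jets at a generic point.
\end{definition}

Equivalently, no non-zero linear differential operator with meromorphic coefficients annihilates it. Density is preserved by analytic continuation. Here is the criterion, which is proved in Appendix B.

\begin{theorem}\label{criterion}
Let $N\geq4$. If $\widetilde\Lf$ is dense for some corner and some family of leading Hamiltonians, then the three assertions of Theorem \ref{main} hold for $\G$.
\end{theorem}

\section{The Periods of a Pair of Vortices}

Assume that $\G_0:=\G_1+\G_2\neq0$ and use the corner $x=z_1-z_2$, $y=w_1-w_2$. Put $\beta_j=\G_j/\G_0$ for $j=1,2$, and
\[
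z_0=\beta_1z_1+\beta_2z_2,\qquad w_0=\beta_1w_1+\beta_2w_2,\qquad u_k=w_0-w_k .
\]
Then $\zeta=(Z,W)$ with $Z=(z_0,z_3,\dots,z_N)$ and $W=(w_0,w_3,\dots,w_N)$. So $B'$ is the reduced phase space of $N-1$ vortices with vorticities $\G'=(\G_0,\G_3,\dots,\G_N)$. Let $H'$ be their Hamiltonian. Substitution in $H$ gives
\[
xy=\e\,A\,\Phi(x,Z)\,\Phi(y,W),\qquad A=\exp(-H'/\G_1\G_2),
\]
where
\[
\Phi(y,W)=\prod_{k\geq3}\phi(y/u_k)^{\G_k},\qquad
\phi(t)=(1-\beta_1t)^{-1/\G_1}(1+\beta_2t)^{-1/\G_2}.
\]
Thus $\Phi$ has exponent $-\G_k/\G_1$ at $y=u_k/\beta_1$ and exponent $-\G_k/\G_2$ at $y=-u_k/\beta_2$.

Let $\gamma$ be a loop based near $y=0$ along which $\Phi$ is single-valued. Its \emph{period} is
\[
f_\gamma(W)=\oint_\gamma\Phi(y,W)\,\frac{dy}y .
\]
On $\gamma$ we have $x=\e A\Phi(y,W)/y+O(\e^2)$. By (\ref{iso}), $\mu Af_\gamma(W)$ is a leading Hamiltonian of weight one. By symmetry, so is $\pm\mu Af_\gamma(Z)$.

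Let $\Pc$ be the complex span of the periods. It has finite dimension, and it contains the constants (take a loop around $0$). Its elements are invariant under affine maps of $W$. It is stable under analytic continuation, which preserves the winding numbers of $\gamma$ around the singular points. Whenever this corner is used, we take $\Lf$ to be generated by
\[
\Lf_1=A\,\Pc(W)+A\,\Pc(Z).
\]

\begin{lemma}\label{small}
Assume that $\G_3=\G_1$, or that $\G_1\neq\G_2$ and $|\G_3|<\min(|\G_1|,|\G_2|)$. Then $\Pc$ contains a function equal to $u_3^2\times$unit near a generic point of $u_3=0$.
\end{lemma}

\begin{proof}
Put $y=u_3t$ and fix a loop in the $t$-plane along which $\phi^{\G_3}$ is single-valued. Since $\log\phi=t^2/2\G_0+O(t^3)$, its period is holomorphic at $u_3=0$ and equals
\[
\text{constant}+\frac{u_3^2}{2\G_0}\Big(\sum_{l\geq4}\frac{\G_l}{u_l^2}\Big)\oint t\,\phi(t)^{\G_3}dt+O(u_3^3).
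\]
We need a loop for which the last integral is not zero. If $\G_3=\G_1$, take a small loop around the simple pole $1/\beta_1$.

Otherwise, the exponents $e_j=-\G_3/\G_j$, $j=1,2$, lie in $(-1,1)\setminus\{0\}$. Take the Pochhammer loop around $1/\beta_1$ and $-1/\beta_2$. The integral is a non-zero multiple of
\[
\mathrm B(e_1+1,e_2+1)\Big(\frac{e_2+1}{\beta_1}-\frac{e_1+1}{\beta_2}\Big)
=\mathrm B(e_1+1,e_2+1)\Big(\frac1{\beta_1}-\frac1{\beta_2}\Big),
\]
where $\mathrm B$ is Euler's function. This is not zero.
\end{proof}

If three vorticities have the same sign, they can be numbered $\G_1,\G_2,\G_3$ so that the lemma applies. Indeed, if two of them are equal we call them $\G_1$ and $\G_3$. If not, we call $\G_3$ the one of least modulus.

\section{Four Vortices}

Here $B'$ is a surface.

\subsection{Brackets of Monomials}

Let $(p,q)$ be local coordinates on a surface, with $\{p,q\}$ a unit at the origin. A function has \emph{exponent} $(\alpha,\beta)$ if it equals $p^\alpha q^\beta\times$unit. If $a\beta-b\alpha\neq0$, the bracket of two functions of exponents $(a,b)$ and $(\alpha,\beta)$ has exponent $(a+\alpha-1,b+\beta-1)$.

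\begin{lemma}\label{monomials}
Let $G_0,G_1,G_2$ have exponents $(e,e),(a,b),(b,a)$ and weights $d_0,d_1,d_1$. Assume that $e\neq0$ and that the vectors
\[
v_0=(e-1,e-1,d_0),\quad v_1=(a-1,b-1,d_1),\quad v_2=(b-1,a-1,d_1)
\]
are linearly independent.
\begin{enumerate}
\item[(i)] If $e\neq1$, the space $\widetilde\Lf$ generated by $G_2$ and the $\ad_{G_0}^mG_1$, $m\geq0$, is dense.
\item[(ii)] If $e=a=1<b$, the space $\widetilde\Lf$ generated by $G_0,G_1,G_2$ is dense.
\end{enumerate}
\end{lemma}

\begin{proof}
Say that $(i_0,i_1,i_2)$ is \emph{reached} if $\widetilde\Lf$ contains an element $e^{dh}p^\alpha q^\beta\times$unit with $(\alpha,\beta,d)=(1,1,0)+\sum i_jv_j$. It is enough to show that the reached triples are Zariski dense in $\CC^3$. Indeed, for each $k$ we can then choose such elements so that the square matrix of the monomials of degree $\leq k$ in their triples $(\alpha,\beta,d)$ is invertible. Apply the monomials of degree $\leq k$ in $p\partial_p,q\partial_q,\partial_h$ to these elements. Up to non-zero factors, the resulting matrix tends to the previous one at the origin. So the $k$-jets are independent.

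(i) As $a\neq b$, every $(m,1,0)$ is reached. Perform a bounded number of further brackets with $G_1$ and $G_2$. Their coefficients are $\pm m(e-1)(a-b)+O(1)$, hence non-zero for large $m$. So, for all $j\geq1$ and $l\geq0$, the triple $(m,j,l)$ is reached for every large $m$.

(ii) Put $\nu=b-1$. At the triple $(i_0,i_1,i_2)$, the coefficients of the brackets with $G_0$, $G_1$, $G_2$ are $\nu$ times
\[
i_1-i_2,\qquad i_1-1-(1+\nu)i_2,\qquad 1+(1+\nu)i_1-i_2 .
\]
Starting from $(0,1,0)$ and using $G_2$ and $G_1$ alternately, we reach every $(0,j,j)$ with $j\geq1$. Given $l\geq1$, we then reach $(0,j+l,j)$ for all large $j$, and finally $(m,j+l,j)$ for all $m$.

In both cases these triples are Zariski dense.
\end{proof}

\subsection{Vorticities not Proportional to $(1,1,-1,-1)$}

\begin{lemma}\label{selection}
Assume that $\G$ is not proportional to a permutation of $(1,1,-1,-1)$. The vortices can be numbered so that $\G_0\neq0$ and the following holds. There are distinct $k,l\in\{0,3,4\}$ with $\G_k+\G_l\neq0$, and $f\in\Pc$ equal to $(w_k-w_l)^\nu\times$unit near $w_k=w_l$, with $\nu>0$.
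\end{lemma}

\begin{proof}
If three vorticities have the same sign, apply Lemma \ref{small} with $\{k,l\}=\{0,3\}$. Otherwise we can scale them to $1,s,-s_1,-s_2$, with $0<s\leq1$ and $0<s_2\leq s_1\leq1$. If $s_1=1$ we may also assume $s_2\leq s$, after changing all signs. There are four cases.

\emph{Case $s_1<1$.} Take $\G=(1,s,-s_1,-s_2)$ and $\{k,l\}=\{3,4\}$. The exponents of $\Phi$ at $u_3/\beta_1$ and $u_4/\beta_1$ are $s_1,s_2\in(0,1)$. The Pochhammer loop around these points has period $(u_3-u_4)^{1+s_1+s_2}\times$unit.

\emph{Case $s_1=1$, $s_2<s<1$.} Apply Lemma \ref{small} to $\G=(1,s,-s_2,-1)$, with $\{k,l\}=\{0,3\}$.

\emph{Case $s_1=s=1$, $s_2<1$.} Apply Lemma \ref{small} to $\G=(1,-s_2,1,-1)$, with $\{k,l\}=\{0,3\}$.

\emph{Case $s_1=1$, $s_2=s<1$.} If $1/s\notin\ZZ$, take $\G=(1,s,-1,-s)$. The only finite singular points of $\Phi$ are $-u_3/\beta_2$ and $u_4/\beta_1$, with exponents $1/s$ and $s$. Use the Pochhammer loop around them. If $1/s\in\ZZ$, take $\G=(s,-1,1,-s)$. The only finite singular points are the pole $u_3/\beta_1$, of order $1/s$, and the point $-u_4/\beta_2$, of exponent $-s$. Use a small loop around the pole.

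When the distance $\delta$ between the two singular points tends to zero, the period is equivalent to a non-zero multiple of $\delta^{1+s+1/s}$ or of $\delta^{1-s-1/s}$ respectively. So it is not constant. The two points stay distinct at $u_3=u_4$, since $\beta_1+\beta_2=1$, so the period is holomorphic there. Subtract its value at that point and take $\{k,l\}=\{3,4\}$.
\end{proof}

\begin{proposition}\label{four}
Theorem \ref{main} holds for these vorticities.
\end{proposition}

\begin{proof}
Let $m$ be the third index in $\{0,3,4\}$. On $B'$ use the coordinates
\[
p=\frac{z_k-z_l}{z_k-z_m},\qquad q=\frac{w_k-w_l}{w_k-w_m}.
\]
Their reduced bracket is holomorphic at the origin, with value $\G_m(\G_k+\G_l)(\G_k^{-1}+\G_l^{-1})\neq0$. Put $e=-\G_k\G_l/\G_1\G_2$. The functions $A$, $Af(W)$, $Af(Z)$ have weight one and exponents $(e,e)$, $(e,e+\nu)$, $(e+\nu,e)$. Lemma \ref{monomials} applies, through (i) if $e\neq1$ and (ii) if $e=1$. We conclude by Theorem \ref{criterion}.
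\end{proof}

\subsection{The Vorticities $(1,1,-1,-1)$}

Here the periods of Section 2 are constant, so we use another corner and go to order three.

\begin{proposition}\label{dipoles}
Theorem \ref{main} holds for $\G=(1,1,-1,-1)$.
\end{proposition}

\begin{proof}
Put
\[
\begin{array}{ll}
\xi=z_1-z_2+z_3-z_4,\qquad& \eta=w_1-w_2-w_3+w_4,\\
p=z_1-z_2-z_3+z_4,& q=w_1-w_2+w_3-w_4.
\end{array}
\]
Then $\{\xi,\eta\}=\{p,q\}=4$, and all other brackets among $\xi,\eta,p,q,P,Q$ vanish. Moreover $C=-PQ$. With $V_P(t)=1/(P^2-t^2)$,
\[
e^H=16\,\big(V_P(\xi)-V_P(p)\big)\,D,\qquad D:=V_Q(q)-V_Q(\eta).
\]
Take the corner $x=z_2-z_3=(P-\xi)/2$, $y=w_2-w_4=(Q-\eta)/2$. Then $\mu=1$ and $\e=e^{-H}$. The functions $p,q,P,Q$ depend on $\zeta$ only, and $(p/P,q/Q)$ are coordinates on $B'$. Solving for $x$ gives $x=\sum_{j\geq1}\e^jK_j$, where
\[
K_1=\frac{4D}P,\qquad K_2=-\frac{64D^2}P\Big(V_P(p)-\frac1{4P^2}\Big).
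\]
Each $K_j$ is a polynomial in $D$ with coefficients depending on $p$ and $P$. In particular it is an even rational function of $\eta=Q-2y$.

The functions $K_1(y)$ commute with one another. So the first order term of (\ref{iso}) is removed by the flow of $\e\int_{y_0}^yK_1dy$. This primitive is the sum of $4(y-y_0)V_Q(q)/P$ and a function of $P,Q,y$. The new Hamiltonian is
\[
\e^2K_2+\e^3\Big(K_3\pm\frac{4(y-y_0)}P\{K_2,V_Q(q)\}\Big)+O(\e^4).
\]

First take a small loop around $\eta=Q$. The residue of $D^2d\eta$ there is $(V_Q(q)-1/4Q^2)/Q$. The holonomy is therefore the product of the flow of a function of $P,Q$ and of a map $\id+\e^2X_{G_0}+O(\e^3)$. Up to a non-zero constant,
\[
G_0=\frac1{PQ}\Big(V_P(p)-\frac1{4P^2}\Big)\Big(V_Q(q)-\frac1{4Q^2}\Big).
\]
The first factor commutes with all holonomy maps, so it disappears from commutators.

Next take a large circle. By parity, $\oint K_j\,dy=0$ for all $j$, whereas $\oint\eta D^2d\eta=4\pi i\,V_Q(q)$. The holonomy is therefore $\id+\e^3X_{G_1}+O(\e^4)$, where, up to a non-zero constant,
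\[
G_1=P^{-2}\,V_P'(p)\,V_Q(q)\,V_Q'(q).
\]
Taking commutators shows that all the $\ad_{G_0}^mG_1$ are leading Hamiltonians.

Finally, exchange $z$ with $w$ and the index $3$ with $4$. This exchanges $x$ with $y$, $p$ with $q$, and $P$ with $Q$. It turns $G_1$ into a leading Hamiltonian $G_2$ of weight three.

At the point $(p/P,q/Q)=(1,1)$, the exponents of $G_0,G_1,G_2$ are $(-1,-1)$, $(-2,-3)$, $(-3,-2)$. The vectors $(-2,-2,2)$, $(-3,-4,3)$, $(-4,-3,3)$ are independent. Lemma \ref{monomials}(i) and Theorem \ref{criterion} apply.
\end{proof}

\section{Five Vortices or More}

Let $N\geq5$, so that $n\geq2$, and assume Theorem \ref{main} for $N-1$ vortices. Three vorticities have the same sign. Number them $\G_1,\G_2,\G_3$ so that Lemma \ref{small} applies, and let $f\in\Pc$ be the function it provides. We use the corner of Section 2. Write $X'=X_{H'}$ on $B'$, so that $X_A=-(A/\G_1\G_2)X'$.

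\subsection{The First Variational Equation}

A \emph{cone field} is an algebraic family of closed cones in the cotangent spaces of $B'$, defined over a Zariski open set.

\begin{lemma}\label{cones}
The only cone fields invariant under the flow of $X_A$ are $0$, $\CC\,dH'$, the annihilator $X'^\perp$ of $X'$, and $T^*B'$.
\end{lemma}

\begin{proof}
Let $\mathcal F\to B'$ be the bundle of symplectic bases whose first vector is $X'$. Its group $\mathbf G$ is the stabilizer of a vector in $Sp(2n,\CC)$, a semidirect product of $Sp(2n-2,\CC)$ and a Heisenberg group. It is connected, and it is perfect because $n\geq2$. Let $\mathbf Z\simeq\CC$ be the centre of the Heisenberg group. Then $\mathcal F/\mathbf Z$ is the bundle $R_1$ for the vorticities $\G'$. The flow of $X_A$ lifts to $\mathcal F$ and induces on $R_1$ the lifted foliation.

We may assume that the cone field is irreducible as a variety. Let $c(r)$ be the Chow point of the cone read in the basis $r$. The map $c$ is rational, equivariant and constant along the flow. So the Chow coordinates of the closure of $\mathbf Z\cdot c(r)$ are rational first integrals on $R_1$. By Theorem \ref{main}(2) for $\G'$, they are constant on the fibres. Hence $\mathbf G\cdot c(r)$ and $\mathbf Z\cdot c(r)$ have the same closure, and $\mathbf G=\mathbf Z\cdot\mathrm{Stab}\,c(r)$. It follows that the stabilizer contains $[\mathbf G,\mathbf G]=\mathbf G$. By Witt's theorem, the closed cones invariant under $\mathbf G$ are the four listed.
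\end{proof}

\subsection{The Dimension}

\begin{lemma}\label{infinite}
The functions $\ad_A^j(Af)$, $j\geq0$, are linearly independent on $B'$.
\end{lemma}

\begin{proof}
Put $p=z_0-z_3$ and $q=w_0-w_3$. Then $\{p,q\}=\G_0^{-1}+\G_3^{-1}\neq0$. Complete $p,q$ by linear coordinates on $M'$ which commute with them. Near a generic point of $p=q=0$, we have $A=(pq)^e\times$unit with $e=-\G_0\G_3/\G_1\G_2<0$, and $f=q^2\times$unit. In a bracket, the terms involving the other coordinates are of higher order. By induction on $j$,
\[
\ad_A^j(Af)=(pq)^{e+j(e-1)}q^2\times\text{unit}.
\]
These orders are distinct. They remain so on $\{C'=1\}$, since the restriction of $C'$ to $p=q=0$ is a non-zero bilinear form.
\end{proof}

\subsection{End of the Induction}

\begin{proposition}\label{induction}
The space $\widetilde\Lf$ is dense.
\end{proposition}

\begin{proof}
Each $\Lf_d$ has finite dimension and is stable under analytic continuation. Its elements have moderate growth, by the regularity of the Gauss--Manin connection \cite{deligne}. The span of the $k$-jets of $\Lf_d$ is thus a rational subbundle of the jet bundle of $B'$. Consequently, the left ideals of differential operators annihilating $\Lf$ and $\widetilde\Lf$ are generated by operators with coefficients in $\CC(B')$.

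\emph{Step 1: $\Lf$ is dense.} The principal symbols of the annihilator of $\Lf$ define a cone field $\Cc$. For $G\in\Lf$, the annihilator is stable under commutation with $X_G$. So $\Cc$ is invariant under the flow of $X_G$, and in particular Lemma \ref{cones} applies.

If $\Cc=0$, the annihilator has finite codimension and $\Lf$ has finite dimension. This contradicts Lemma \ref{infinite}. If $\Cc$ is $\CC\,dH'$ or $X'^\perp$, the flow of $X_{Af}$ preserves the line spanned by $dA$. Then $\{A,Af\}$ is a function of $A$, so $\ad_A^2(Af)=0$. This contradicts Lemma \ref{infinite} again. Hence $\Cc=T^*B'$, and the annihilator is zero.

\emph{Step 2: $\widetilde\Lf$ is dense.} Suppose not. At a generic point $(h,m)\in\CC\times B'$, its symbols define a proper cone $\widetilde\Cc$ in $T^*_mB'\oplus\CC\,dh$. By Step 1, the dimension of the space of $k$-jets of $\widetilde\Lf$ grows at least like $k^{2n}$. So $\widetilde\Cc$ has dimension $2n$.

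View the elements of $\widetilde\Lf$ as Hamiltonian fields depending on the parameter $h$. Their flows preserve $\widetilde\Cc$. Consider the linear parts of those which vanish at $(h,m)$. By Step 1 they form a Lie algebra which maps onto $\mathfrak{sp}(T_mB')$. By Levi's theorem it contains a copy of $\mathfrak{sp}(2n,\CC)$, and this copy fixes a vector $Y=\partial_h+Y_0$. The only hypersurface cone invariant under it is $Y^\perp$. So $Y^\perp$ is the top-dimensional part of $\widetilde\Cc$.

It follows that $Y_0$ is a rational vector field on $B'$ and that $[e^hX_A,Y]$ is proportional to $Y$. This bracket kills $h$, so it is zero. In other words,
\[
[X_A,Y_0]=X_A .
\]
The fields $X'$ and $Y_0$ thus span an $X_A$-invariant subbundle of rank at most two. By Lemma \ref{cones} and symplectic duality, invariant subbundles have rank $0$, $1$, $2n-1$ or $2n$. As $n\geq2$, we get $Y_0=\varphi X'$ with $\varphi$ rational, and then $X'\varphi=1$. But now $d\varphi$ and $dH'$ span an invariant subbundle of rank two. This is a contradiction.
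\end{proof}

Propositions \ref{four}, \ref{dipoles} and \ref{induction}, together with Theorem \ref{criterion}, prove Theorem \ref{main} by induction on $N$.

\appendix
\bigskip
\centerline{\textbf{\Large Appendix}}

\section{Dense Spaces of Functions}

\begin{lemma}\label{real}
Let $V$ be a real vector space of holomorphic functions on a connected manifold $\Omega$, whose complex span is dense. For each $k$, the $k$-jets of $V$ fill the complex space of $k$-jets at every point of some non-empty open set.
\end{lemma}

\begin{proof}
First, a subspace of finite codimension in a dense space is dense. Indeed, suppose that an operator $L_1\neq0$ kills the subspace. The image of the whole space under $L_1$ has finite dimension, so it is killed by some $L_2\neq0$. Then $L_2L_1\neq0$ kills the whole space.

Extend $v\mapsto v$ and $v\mapsto\bar v$ linearly to $V\otimes\CC$. Their images are dense spaces on $\Omega$ and on the conjugate manifold $\overline\Omega$. Choose $o\in\Omega$ at which the first map gives all $k$-jets. The elements whose $k$-jet at $o$ is zero form a subspace of finite codimension. So the second map sends them onto all $k$-jets at some $o'\in\overline\Omega$.

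Thus $V\otimes\CC$ maps onto the direct sum of the jet spaces at $o$ and $o'$. The same then holds outside a proper analytic subset of $\Omega\times\overline\Omega$. Such a subset cannot contain the diagonal, and on the diagonal the property is the one we want.
\end{proof}

\section{The Proofs}

We prove Theorem \ref{criterion}. Assume that $\widetilde\Lf$ is dense.

\subsection{The Malgrange Pseudogroup}

The quotient of $\Sigma\cap\{C=1\}$ by $E$ is a transversal to $X$ in $B$. It has algebraic coordinates $(m,x/a)$, where $m\in U'$ is the class of $\zeta$. We replace $x/a$ by $\tau$; this change is holomorphic up to $\tau=0$. The symplectic form on a level of $\tau$ is holomorphic in $\tau$, and at $\tau=0$ it is that of $B'$. By Darboux's theorem with parameters, a change $m\mapsto m+O(\tau)$ makes it equal to that of $B'$ for all $\tau$. The holonomy maps attached to our family still read $\id+\e^dX_G+o(\e^d)$.

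Up to a constant factor in $h$, an adapted frame over this transversal is the inverse of a map
\[
(h,u)\mapsto\big(r(h,u),\,\e e^h\big),
\]
with $r$ symplectic in $u$. Let $R'$ be the connected manifold of $k$-jets of such $r$.

A non-zero rational first integral $J$ on $R_k$ restricts to a meromorphic function on $R'\times\{|\tau|<\tau_0\}$. Write $J=\tau^lJ_0+O(\tau^{l+1})$, with $J_0\neq0$ meromorphic on $R'$. A holonomy map fixes $\tau$ and acts on $R'$ as $\id+\e^dY+o(\e^d)$, where $Y$ is the prolongation of $e^{dh}X_G$. As $J$ is invariant, $YJ_0=0$.

So $J_0$ is killed by the prolongations of all the Hamiltonian fields of $\widetilde\Lf$. By density these span the tangent space of $R'$ at a generic point. Hence $J_0$ is constant. The function $J-J_0\tau^l$ is again invariant under holonomy, and we repeat the argument with it. We find that $J$ depends on $\tau$ only. Therefore $dJ\wedge dH=0$, which proves (2).

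\subsection{Meromorphic First Integrals}

A first integral may be wild as $\e\to0$, so it need not have a leading term. We take a limit of positive currents instead.

\emph{The limit algebra.} Consider the real span of the iterated brackets of our functions $e^{dh}G$. By Lemma \ref{real}, we can fix $(h_0,m_0)$ near which its $3$-jets fill the jet space. Using $E$ and the scalings, take a point of $\{C'=1\}\cap U$ above $m_0$. Let $\Lambda$ be a small connected piece of the level of $(P,Q,I')$ through this point. It has dimension $2n+1$, and it projects submersively to $B'$ with fibres tangent to $X_{C'}$.

Regard a function $v$ on $B'$ as a function on $M'$ invariant under $E$ and the scalings. The fields $X_v$ span a hyperplane field $\mathcal D$ on $\Lambda$, transversal to $X_{C'}$. We have $\{v,v'\}=v''/C'$, where $v''$ is the reduced bracket. So $[X_v,X_{v'}]$ has the component $\pm v''X_{C'}$, and $\mathcal D$ is nowhere integrable.

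Let $\lambda$ be the degree of homogeneity of $\e$ in $z$. A leading Hamiltonian of weight $d$, or a bracket of total weight $d$, equals $C'^{\,1-d\lambda}$ times a function on $B'$. Let $\mathfrak h$ be the real Lie algebra of vector fields on $\Lambda$ generated by the $e^{dh_0}X_G$, for $G$ in our family. The element of $\mathfrak h$ corresponding to a function $v(h,m)$ is
\[
X_v+(v-\lambda\,\partial_hv)\,X_{C'},\qquad\text{evaluated at }h=h_0 .
\]
We may prescribe the $3$-jet of $v$, and in particular take it independent of $h$. Hence $\mathfrak h$ spans the real tangent space at every point of $\Lambda$. Taking $v$ quadratic, we see that the elements vanishing at a point induce all of $\mathfrak{sp}(2n,\CC)$ on $\mathcal D$ there.

\emph{The currents.} Suppose that $F$ is a meromorphic first integral with $dF\wedge dH\wedge dP\wedge dQ\wedge dI\neq0$. On almost every level of $(\e,P,Q,I)$ in $\Sigma$, it restricts to a non-constant meromorphic function. Choose such levels, with $\e_i=t_ie^{h_0}(1+o(1))$ and $t_i\to0^+$, which converge to $\Lambda$. Identify them with $\Lambda$ by holomorphic maps converging to the identity. We obtain non-constant meromorphic functions $F_i$ on $\Lambda$. For each $G$ in our family, $F_i$ is invariant under a map
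\[
g_i=\id+t_i^d\,e^{dh_0}X_G+o(t_i^d).
\]

Let $S_i$ be the pull-back of the Fubini--Study form by $F_i$. Locally it is a multiple of $dd^c\log(|F_i'|^2+|F_i''|^2)$, where $F_i=F_i'/F_i''$ in lowest terms. It is a closed positive $(1,1)$-current, invariant under the maps $g_i$, and non-zero on every open set. Normalize it to have mass one on a fixed closed ball $K\subset\Lambda$.

By Chow's connectivity theorem, each point of $\Lambda$ has a neighbourhood which is sent into the interior of $K$ by a composition of real flows of generators of $\mathfrak h$. Such a composition is a locally uniform limit of compositions of the maps $g_i^{\pm1}$. So the masses of the $S_i$ are locally bounded. By weak compactness \cite[Ch.~III]{demailly}, a subsequence converges to a closed positive current $S$, whose mass on $K$ is at least one.

For a test form $\psi$ we have $\langle S_i,(g_{i*}\psi-\psi)/t_i^d\rangle=0$. In the limit, the Lie derivatives of $S$ along the generators of $\mathfrak h$ vanish. So $S$ is $\mathfrak h$-invariant. Since $\mathfrak h$ is transitive, $S$ is a smooth form.

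A semi-positive Hermitian form on $\CC^{2n}$ invariant under $\mathfrak{sp}(2n,\CC)$ is zero. Hence the kernel of $S$ is exactly $\mathcal D$ wherever $S\neq0$. But the kernel of a closed form of constant rank is integrable. This contradiction proves (1).

\subsection{Irreducibility}

Put $\mathbb F=\CC(B)$, with the derivation $X$. We use only assertion (2).

\begin{lemma}\label{gap}
Let $K$ be a differential field, finitely generated as a field over $\CC$, which lies with $\mathbb F$ in a common differential extension. The transcendence degree of $K\mathbb F$ over $K$ is either $0$ or at least $2n$.
\end{lemma}

\begin{proof}
Call this degree $d$ and assume $d>0$. Choose a variety $T$ with function field $K\mathbb F$, fibred over a model of $K$. The fibres map to $d$-dimensional subvarieties of $B$. These cover a dense subset of $B$, and the local flow of $X$ permutes their germs. At a generic point of $T$, such a subvariety projects to a germ of submanifold $\mathcal W$ of the local space of trajectories.

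If $\mathcal W$ is a point, the generic trajectory is algebraic. Its Chow coordinates then give $2n+1$ independent rational first integrals. This contradicts (2) for $k=0$. If the tangent space of $\mathcal W$ contains $\ker dH$, then $d\geq2n$.

In the remaining case, consider the $k$-jets of all the germs $\mathcal W$ based at a generic point of $B$. They form a constructible set of dimension at most $\dim T$. Read its closure in adapted frames. The Chow coordinates of its equidimensional parts are rational first integrals on $R_k$. By (2), this closure is invariant under the structure group of $R_k$.

Choose a local first integral $\psi$ which vanishes on $\mathcal W$ and satisfies $d\psi\wedge dH\neq0$ at the base point. The flow of a Hamiltonian $G$ displaces $\mathcal W$, to first order, by $\{\psi,G\}|_{\mathcal W}$. The field $\{\psi,\cdot\}$ does not vanish. So this displacement can be any function vanishing at the base point, even with $G$ vanishing there to second order. The orbit of the $k$-jet of $\mathcal W$ therefore has dimension at least $k$. This is impossible for $k>\dim T$.
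\end{proof}

Suppose now that $\mathbb F\subset K_s$ for a tower as in Section 1.1, with $r=2n$. Let $d_i$ be the transcendence degree of $K_i\mathbb F$ over $K_i$. Then $d_0=2n+2$ and $d_s=0$. By the lemma there is an $i$ with $d_i\geq2n$ and $d_{i+1}=0$. The step $K_i\subset K_{i+1}$ has transcendence degree at least $2n$, so it is linear or abelian.

We finish with the splitting of such steps that underlies the decomposable extensions of \cite{nishioka}. Adjoin to $K_s$ a generic fundamental matrix of the same linear system, or a generic point of the abelian variety with the same logarithmic derivative. Let $K$ be the field it generates over $K_i$. It is free from $K_s$ over $K_i$, so $K\mathbb F$ has transcendence degree $d_i\geq2$ over $K$.

The field $KK_{i+1}$ is generated over $K$ by finitely many constants. Adjoin them one at a time. The transcendence degree of $\mathbb F$ drops by at most one at each step and ends at zero. It therefore takes the value one, contrary to Lemma \ref{gap}. This proves (3) and completes the proof of Theorem \ref{criterion}. \qed

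\end{document}
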